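# Free Fisher information is attained by random matrices, and free Stein dimension bounds microstates dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dabrowski proved that a Connes-embeddable $N$-tuple with Lipschitz conjugate variables has microstates free entropy dimension $\delta_0=N$. We remove the Lipschitz hypothesis and strengthen the conclusion. Every embeddable tuple with finite free Fisher information has random matrix models whose classical Fisher information converges to $\Phi^*$. Its microstates entropy is therefore finite and satisfies the sharp Stam inequality. We deduce that $\delta_0$ is at least the free Stein dimension for every embeddable tuple. In particular, $\delta_0=\beta_1^{(2)}-\beta_0^{(2)}+1$ for every finitely generated hyperlinear group.

## 1. Introduction

Let $X=(X_1,\dots,X_N)$ be bounded self-adjoint elements of a tracial von Neumann algebra. Call $X$ *embeddable* if $W^*(X)$ embeds in $R^\omega$ preserving the trace. We write $\chi,\delta_0$ for Voiculescu's microstates free entropy and modified dimension [V2, V3]. We write $\Phi^*,\chi^*,\delta^*$ for the non-microstates Fisher information, entropy and dimension [V5].

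### Previous results

Biane, Capitaine and Guionnet [BCG] proved $\chi\le\chi^*$, and hence $\delta_0\le\delta^*$. Lower bounds have required regularity or special structure.

* Shlyakhtenko [S2] proved $\delta_0(X)=N$ for embeddable tuples with analytic conjugate variables $\xi_j$. Dabrowski [D1, Corollary 25] weakened analyticity to the Lipschitz condition $\bar\partial_i\xi_j\in M\bar\otimes M^{op}$, and named finite Fisher information as a natural further goal. To my knowledge this has remained the best criterion of its kind. It is the one applied in [MiSp] and, recently, in [Di].
* The equality $\chi=\chi^*$ holds for suitable convex potentials, by work of Dabrowski and Jekel (see the account in [Je]). It fails in general, even when both sides are finite [O]. Jekel [Je] exhibits matrix models whose Fisher information stays strictly above $\Phi^*$ in the limit.
* Charlesworth and Nelson [CN] introduced the free Stein dimension $\sigma(X)$, recalled in §2, and proved $\sigma\le\delta^*$.
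* For generators of a group algebra, $\delta^*=\beta_1^{(2)}-\beta_0^{(2)}+1$ [MS]. The same formula for $\delta_0$ was known for special classes of groups, for example in [BDJ, S2].

### New results

Let $I_k$ be the normalized classical Fisher information of a random tuple of $k\times k$ matrices (§2.2).

**Theorem A.** *Let $X$ be embeddable with $\Phi^*(X)<\infty$, and let $R>\max_j\|X_j\|$. There are random $N$-tuples $A^{(k)}$ of Hermitian $k\times k$ matrices, of norm at most $R$, whose moments converge in probability to those of $X$ and for which*
$$\lim_{k\to\infty}I_k(A^{(k)})=\Phi^*(X).$$
*Moreover,*
$$\chi(X)\ \ge\ \frac N2\log\frac{2\pi eN}{\Phi^*(X)}\ >\ -\infty ,\tag{1}$$
*even if $\chi$ is defined with $\liminf_k$ in place of $\limsup_k$.*

Equality holds in (1) for a standard semicircular family. Theorem A is compatible with [Je], which concerns models obtained by running the Ornstein–Uhlenbeck flow from an earlier law.

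**Theorem B.** *Every embeddable tuple satisfies $\delta_0(X)\ge\sigma(X)$. In particular, $\delta_0(X)=N$ if $\Phi^*(X)<\infty$, and more generally if the free difference quotient $\partial=(\partial_1,\dots,\partial_N)$ is well defined and closable on $L^2(W^*(X))$.*

**Corollary C.**

1. *Let $\Gamma$ be a finitely generated hyperlinear (for example, sofic) group, and let $X$ be a self-adjoint generating tuple of $\mathbb C\Gamma$. Then*
$$\delta_0(X)=\delta^*(X)=\beta_1^{(2)}(\Gamma)-\beta_0^{(2)}(\Gamma)+1 .$$
*If $\beta_1^{(2)}(\Gamma)>0$, then $L\Gamma$ has no Cartan subalgebra and is not strongly $1$-bounded.*
2. *For an infinite finitely presented sofic group, $L\Gamma$ is strongly $1$-bounded if and only if $\beta_1^{(2)}(\Gamma)=0$.*
3. *A $q$-Gaussian $N$-tuple has finite microstates free entropy for all $N$ and all $-1<q<1$.*

The "if" direction of (2) is due to Shlyakhtenko [S3]; the equivalence is stated as an expectation in [C+]. For small $|q|$, (3) also follows from [GS]. We do not claim that $\delta_0=\delta^*$ for all embeddable tuples.

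### Method

As in [S2, D1], the guiding object is the stationary equation $dX=dS-\frac12\xi\,dt$, but we never solve it. We show that one suitably chosen Euler step almost preserves the law and almost does not increase $\Phi^*$, to first order. This needs only $\xi\in L^2$. We apply the step at a minimizer of a functional containing *both* microstates entropy and non-microstates Fisher information. Minimality limits the entropy that the step can produce, and this bounds the Fisher information of a matrix model.

We repeatedly split an integration by parts between a variable and added noise. This device comes from [S1] and the literature on Stein kernels; see [CN].

## 2. Preliminaries

### 2.1 Free calculus

All inner products are real parts of the usual ones. Thus $\langle a,b\rangle=\operatorname{Re}\sum_j\tau(a_j^*b_j)$ for tuples. From now on $\|\cdot\|$ denotes the Hilbert norm, and $\|\cdot\|_\infty$ the largest operator norm of an entry. In $M\otimes M^{op}$ we use
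$$(a\otimes b)(c\otimes d)=ac\otimes db,\quad (a\otimes b)^*=a^*\otimes b^*,\quad (a\otimes b)^\dagger=b^*\otimes a^*,\quad (a\otimes b)\#y=ayb .$$
Let $\mathcal K(M)=M_N(L^2(M\bar\otimes M^{op}))$, with $\langle U,V\rangle=\sum_{i,j}\langle U_{ij},V_{ij}\rangle$ and identity matrix $\mathbf 1$. On matrices, $*$ is the matrix adjoint, $\dagger$ acts entrywise, and $(U\#y)_i=\sum_jU_{ij}\#y_j$.

We use two algebras $\mathcal A$ of test functions.

* $\mathcal P=\mathbb C\langle x_1,\dots,x_N\rangle$, with the derivations $\partial_jx_l=1_{j=l}\,1\otimes1$. It is evaluated at bounded self-adjoint tuples.
* $\mathcal R$, the group algebra of the free group on $u_1,\dots,u_N$. It is evaluated at self-adjoint affiliated operators $Y_j$ by $u_j\mapsto(Y_j-i)(Y_j+i)^{-1}$. It is generated by $r_j=(1-u_j)/2i$ and $r_j^*$, where $r_j(Y)=(Y_j+i)^{-1}$. Its derivations are given by $\partial_jr_l=-1_{j=l}\,r_j\otimes r_j$.

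In both algebras, $\partial_j(p^*)=(\partial_jp)^\dagger$ and $(\partial_i\otimes1)\partial_j=(1\otimes\partial_j)\partial_i$. For $Q\in\mathcal A^N$ put $JQ=(\partial_jQ_i)_{i,j}$.

Let $M=W^*(Y)$. A *Stein pair* for $Y$ on $\mathcal A$ is a pair $(U,b)\in\mathcal K(M)\times L^2(M)^N$ such that
$$\langle U,JQ(Y)\rangle=\langle b,Q(Y)\rangle\qquad(Q\in\mathcal A^N).$$
Replacing $Q$ by $iQ$ gives the same identity for complex inner products. If $(\mathbf 1,\xi)$ is a Stein pair, then $\xi$ is unique and self-adjoint, and is called the *conjugate system*.

For bounded $X$ and $\mathcal A=\mathcal P$, one sets $\Phi^*(X)=\|\xi\|^2$, or $\infty$ if there is no conjugate system. The free Stein dimension of [CN] is
$$\sigma(X)=N-\inf\{\|\mathbf 1-U\|^2:\ (U,b)\text{ is a Stein pair for }X\text{ on }\mathcal P\}.$$

Let $\mathcal T$ be the compact space of tracial states on $\mathcal R$, with a metric $d$ for pointwise convergence. Write $\nu_Y\in\mathcal T$ for the law of $Y$. Define
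$$\Phi(\nu)=\sup_{Q\in\mathcal R^N}\big(2\langle\mathbf 1,JQ\rangle_\nu-\|Q\|_\nu^2\big)\in[0,\infty].$$
This function is lower semicontinuous. By the Riesz representation theorem, $\Phi(\nu_Y)$ is finite exactly when $Y$ has a conjugate system $\xi$ on $\mathcal R$, and then it equals $\|\xi\|^2$.

For bounded $X$ we have $\Phi(\nu_X)\le\Phi^*(X)$. Indeed, approximating $(x\pm i)^{-1}$ by polynomials in $C^1$ on a compact interval extends the conjugate relation from $\mathcal P$ to $\mathcal R$.

The next lemma is standard; compare [V5, S1].

**Lemma 1.** *Let $S$ be a standard semicircular $N$-tuple free from $M=W^*(Y)$. Put $\mathcal B=\mathcal A*\mathbb C\langle s_1,\dots,s_N\rangle$, and extend $\partial_j$ by $\partial_js_l=0$. Let $J_Y,J_S$ be the Jacobians in the two sets of variables, evaluated at $(Y,S)$.*

(a) *There is a linear map $q\mapsto\bar q$ from $\mathcal B$ to $\mathcal A$ with*
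$$E_M[q(Y,S)]=\bar q(Y),\qquad (E_M\otimes E_M)[\partial_jq(Y,S)]=\partial_j\bar q(Y).$$
*Hence every Stein pair for $Y$ satisfies $\langle U,J_YQ\rangle=\langle b,Q(Y,S)\rangle$ for $Q\in\mathcal B^N$.*

(b) *The map $V\mapsto V\#S$ is an isometry on $\mathcal K(M)$ with range orthogonal to $L^2(M)^N$. For $Q\in\mathcal B^N$ it satisfies $\langle V,J_SQ\rangle=\langle V\#S,Q(Y,S)\rangle$.*

*Proof.* (a) Let $q=a_0s_{i_1}a_1\cdots s_{i_n}a_n$. The semicircular moment formula writes $E_M[q(Y,S)]$ as a sum over noncrossing pairings of the letters $s$ with matching indices. Each term is a scalar (a product of traces) times the ordered product of those $a_l(Y)$ not enclosed by any pair. Define $\bar q$ by the same sum, leaving these outer $a_l$ unevaluated.

Apply $E_M\otimes E_M$ to the term of $\partial_jq$ in which $a_l$ is differentiated. The result is the corresponding sum over pairings in which no pair encloses $a_l$. Summing over $l$ gives the Leibniz expansion of $\partial_j\bar q$.

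(b) The first assertion follows from freeness. For the second, apply the identity $\tau(S_jq)=(\tau\otimes\tau)(\partial_{s_j}q)$, valid for polynomials in $S$ with coefficients in $M$, to $a^*qb^*$ with $a,b\in M$. Then use linearity and density. ∎

### 2.2 Matrices

Let $\mathbb M_k$ be the space of $N$-tuples of Hermitian $k\times k$ matrices. Its inner product, and hence its Lebesgue measure, are defined by the normalized trace $\operatorname{tr}$. The letter $G$ always denotes a GUE tuple, that is, a centered Gaussian vector in $\mathbb M_k$ of covariance $k^{-2}\mathrm{Id}$, independent of everything else.

For an orthonormal basis $(e_a)$ of the Hermitian matrices,
$$k^{-2}\textstyle\sum_a e_aCe_a=\operatorname{tr}(C)1.\tag{2}$$
Thus a self-adjoint $P\in\mathcal A^N$, viewed as a vector field on $\mathbb M_k$, satisfies $k^{-2}\operatorname{div}P(A)=\langle\mathbf 1,JP(A)\rangle$.

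Let $\Gamma_R(X;m,k,\gamma)\subset\mathbb M_k$ be the set of tuples with $\|A\|_\infty\le R$ whose moments of degree at most $m$ are within $\gamma$ of those of $X$. In our normalization,
$$\chi(X)=\sup_R\inf_{m,\gamma}\limsup_k\big(k^{-2}\log\operatorname{vol}\Gamma_R(X;m,k,\gamma)+N\log k\big).$$
Let $K_\varepsilon$ denote the covering number by $\|\cdot\|$-balls of radius $\varepsilon$. Jung [J1] proved that
$$\delta_0(X)=\limsup_{\varepsilon\to0}\frac1{|\log\varepsilon|}\,\sup_R\inf_{m,\gamma}\limsup_k k^{-2}\log K_\varepsilon\big(\Gamma_R(X;m,k,\gamma)\big).\tag{3}$$

For a random $A\in\mathbb M_k$ with density $\rho$, set
$$H_k(A)=-k^{-2}\!\int\rho\log\rho+N\log k,\qquad I_k(A)=4k^{-4}\!\int\|\nabla\sqrt\rho\|^2 .$$
We put $I_k(A)=\infty$ unless $A$ has a density with $\sqrt\rho\in W^{1,2}$. We use the following classical facts, assuming finite second moment wherever entropy appears.

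* **(F1)** If a square-integrable random vector $B$ satisfies $k^{-2}\mathbb E\operatorname{div}f(A)=\mathbb E\langle B,f(A)\rangle$ for all $C_c^\infty$ fields $f$, then $I_k(A)\le\mathbb E\|B\|^2$. If $I_k(A)<\infty$, the *score* $\Xi=-k^{-2}\nabla\log\rho(A)$ satisfies this identity, also for bounded smooth $f$ with bounded derivative, and $I_k(A)=\mathbb E\|\Xi\|^2$.
* **(F2)** Stam's inequality and the Gaussian bound:
$$\tfrac N2\log\big(2\pi eN/I_k(A)\big)\le H_k(A)\le\tfrac N2\log\big(2\pi e\,\mathbb E\|A\|^2/N\big).$$
* **(F3)** Adding an independent vector does not decrease $H_k$ and does not increase $I_k$. For $t>0$, de Bruijn's identity reads $\frac d{dt}H_k(A+\sqrt tG)=\frac12I_k(A+\sqrt tG)$.

The normalized relative entropy with respect to $G$ is
$$D_k(A)=k^{-2}\mathrm{KL}(A\,\|\,G)=\tfrac12\mathbb E\|A\|^2-H_k(A)+\tfrac N2\log2\pi\ \in[0,\infty].$$
The Gibbs variational inequality, applied to the function $k^2\|A\|^2/4$, gives
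$$\mathbb E\|A\|^2\le4D_k(A)+2N\log2.\tag{4}$$

## 3. One Langevin step

**Lemma 2.** *Let $Y$ be a self-adjoint affiliated tuple with law $\nu$ and conjugate system $\xi$ on $\mathcal R$. Let $S$ be a standard semicircular tuple free from $Y$. For every $\eta>0$ there is a self-adjoint $P\in\mathcal R^N$ with $\|P(Y)-\xi\|\le\eta$ such that the laws $\nu_h$ of*
$$Y_h=Y-\tfrac h2P(Y)+\sqrt h\,S$$
*satisfy, as $h\downarrow0$,*
$$\Phi(\nu_h)\le\Phi(\nu)+\eta h+o(h),\tag{5}$$
$$|\nu_h(g)-\nu(g)|\le C_g\,\eta h+o(h)\qquad(g\in\mathcal R).\tag{6}$$
*The constant $C_g$ does not depend on $\eta$ or $P$.*

*Proof.* **Choice of $P$.** Let $\mathcal G$ be the closure of $\{(Q(Y),JQ(Y)):Q\in\mathcal R^N\}$ in $L^2(M)^N\oplus\mathcal K(M)$. For $\lambda>0$, let $(f,F)$ be the unique minimizer on $\mathcal G$ of
$$\|f-\xi\|^2+\lambda\|F\|^2 .$$
Since $\mathcal R(Y)$ is dense in $L^2(M)$, the minimum tends to $0$ with $\lambda$. Fix $\lambda$ such that $\|f-\xi\|<\eta$, and put $c=(\xi-f)/\lambda$.

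The Euler equation says that $\langle F,F'\rangle=\langle c,f'\rangle$ for all $(f',F')\in\mathcal G$. Thus $(F,c)$ is a Stein pair. Taking $(f',F')=(f,F)$ gives
$$\langle\xi,c\rangle=\langle f,c\rangle+\lambda\|c\|^2\ge\|F\|^2.\tag{7}$$
By uniqueness, $(f,F)=(f^*,F^\dagger)$. So $(f,F)$ is a limit of pairs $(P(Y),JP(Y))$ with $P$ self-adjoint. Choose such a $P$ with
$$\|P(Y)-\xi\|\le\eta,\qquad\tfrac14\big(\|F\|+\|JP(Y)\|\big)^2\le\|F\|^2+\eta.\tag{8}$$

**The chain rule.** Put $w_j=\sqrt hS_j-\frac h2P_j(Y)$. For small $h$ we have $\|w\|_\infty\le\frac12$, and
$$r_j(Y_h)=\sum_{n\ge0}\big(-r_j(Y)w_j\big)^nr_j(Y).\tag{9}$$
Each term comes from the algebra $\mathcal B$ of Lemma 1, and its derivatives have operator norm $O((n+1)2^{-n})$. Passing to the limit, the integration by parts identities of Lemma 1 therefore apply to $Q(Y_h)$ for every $Q\in\mathcal R^N$.

Summing the differentiated series gives the chain rule for $r_j$, hence for $r_j^*$, hence for all of $\mathcal R$. With $L=\mathbf 1-\frac h2JP(Y)$, it reads
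$$J_Y[Q(Y_h)]=JQ(Y_h)\,L,\qquad J_S[Q(Y_h)]=\sqrt h\,JQ(Y_h).$$

**Proof of (5).** The pair $(U,b)=(\mathbf 1-\frac h2F,\ \xi-\frac h2c)$ is a Stein pair for $Y$. Since $JP(Y)$ is bounded, the matrix
$$V=\mathbf 1-UL^*=\tfrac h2\big(F+JP(Y)^*\big)-\tfrac{h^2}4F\,JP(Y)^*$$
belongs to $\mathcal K(M)$. For $Q\in\mathcal R^N$, Lemma 1 gives
$$\langle\mathbf 1,JQ(Y_h)\rangle=\langle U,JQ(Y_h)L\rangle+\langle V,JQ(Y_h)\rangle=\big\langle b+h^{-1/2}V\#S,\ Q(Y_h)\big\rangle .$$
The vectors $b$ and $V\#S$ are orthogonal, so
$$\Phi(\nu_h)\le\|b\|^2+h^{-1}\|V\|^2\le\|\xi\|^2-h\langle\xi,c\rangle+\tfrac h4\big(\|F\|+\|JP(Y)\|\big)^2+O(h^2).$$
Now (7) and (8) give (5).

**Proof of (6).** Write $(a\otimes a'\otimes a'')\#(y,z)=aya'za''$. By (9) and the Leibniz rule, in operator norm,
$$g(Y_h)=g(Y)+\sum_j\partial_jg(Y)\#w_j+\sum_{i,j}\big((\partial_i\otimes1)\partial_jg\big)(Y)\#(w_i,w_j)+O(h^{3/2}).$$
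Let $g_j\in\mathcal R$ be the cyclic derivative, obtained from $\partial_jg$ by $a\otimes a'\mapsto a'a$. If $(\partial_j\otimes1)\partial_jg=\sum a\otimes a'\otimes a''$, then coassociativity gives
$$\partial_jg_j=\sum(a'\otimes a''a+a''a\otimes a').$$
Also $\tau(aS_ia'S_ja'')=1_{i=j}\tau(a')\tau(a''a)$. Taking traces in the expansion, with everything evaluated at $Y$, we obtain
$$\nu_h(g)-\nu(g)=\frac h2\sum_j\big[(\tau\otimes\tau)(\partial_jg_j)-\tau(P_jg_j)\big]+O(h^{3/2})=\frac h2\sum_j\tau\big((\xi_j-P_j)g_j\big)+O(h^{3/2}).$$
The Cauchy–Schwarz inequality gives (6). ∎

## 4. Proof of Theorem A

### 4.1 Models

Fix a nonprincipal ultrafilter $\omega$ on $\mathbb N$. A *model* for $\nu\in\mathcal T$ is a sequence $A=(A^{(k)})$ of random elements of $\mathbb M_k$ with $\lim_\omega\mathbb E\,d(\nu_{A^{(k)}},\nu)=0$. No norm bound is imposed. We usually omit the superscript $k$. Define
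$$\mathcal D(\nu)=\inf_A\lim_\omega D_k(A),\qquad\mathcal I(\nu)=\inf_A\lim_\omega I_k(A),$$
where $A$ ranges over models for $\nu$ and $\inf\emptyset=\infty$. We need three observations.

**(M1)** *Both functions are lower semicontinuous, and the infima are attained when finite.*

Suppose $\nu_n\to\nu$ and $A_n$ is a model for $\nu_n$ with finite value $c_n\to c$. Choose decreasing sets $\Omega_n\in\omega$, with $\Omega_n\subset[n,\infty)$, on which $\mathbb E\,d(\nu_{A_n^{(k)}},\nu_n)<1/n$ and the value at level $k$ is less than $c_n+1/n$. Using $A_n^{(k)}$ for $k\in\Omega_n\setminus\Omega_{n+1}$ gives a model for $\nu$ with value at most $c$. This proves both assertions.

**(M2)** *If $A$ is a model for $\nu_Y$ and $P\in\mathcal R^N$ is self-adjoint, then for small $h$ the tuple $A-\frac h2P(A)+\sqrt hG$ is a model for the law of $Y-\frac h2P(Y)+\sqrt hS$.*

With probability tending to one, $\|G\|_\infty\le3$. On this event the matrix version of (9) converges uniformly in $k$ and $A$. Apply Voiculescu's asymptotic freeness of $G$ from the independent contractions $r_j(A)$ to the partial sums.

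**(M3)** *Let $A$ be a model for $\nu$ with $\lim_\omega D_k(A)<\infty$. Then $\nu=\nu_Y$ for a tuple $Y$ in $L^2$, and $\lim_\omega\mathbb E\langle A,P(A)\rangle=\langle Y,P(Y)\rangle$ for all $P\in\mathcal R^N$. If $Y$ has a conjugate system $\xi$, then $\langle Y,\xi\rangle=N$.*

By (4), $\lim_\omega\mathbb E\|A\|^2<\infty$. Identify the circle with $\mathbb R\cup\{\infty\}$ by the Cayley transform. The functions $\min(x^2,n)$ are continuous there. So each marginal $\nu_j$ of $\nu$ has finite second moment and no atom at $\infty$, which gives $Y$ in the GNS representation.

To obtain the limit, replace the coordinate function $x$ by a $\psi\in C_c(\mathbb R)$ with $|x-\psi(x)|\le x^2/n$. Since $P$ is uniformly bounded, this changes both sides by $O(1/n)$.

Finally, the identity
$$\tau(\xi_j\psi(Y_j))=\iint\frac{\psi(x)-\psi(y)}{x-y}\,d\nu_j(x)\,d\nu_j(y)$$
holds for Laurent polynomials in the Cayley transform. By $C^1$ approximation on the circle it holds for $\psi\in C_c^\infty(\mathbb R)$. Apply it to $n\psi(x/n)$, where $\psi(x)=x$ near $0$, and let $n\to\infty$. This gives $\tau(\xi_jY_j)=1$.

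### 4.2 The variational argument

**Proposition 3.** *If $\mathcal D(\mu)<\infty$, then $\mathcal I(\mu)\le\Phi(\mu)$.*

*Proof.* We may assume $\Phi(\mu)<\infty$. Enumerate the free group as $v_1,v_2,\dots$, and set
$$\Psi_n(\nu)=\frac1n\mathcal D(\nu)+\Phi(\nu)+n\sum_{l\le n}|\nu(v_l)-\mu(v_l)|^2 .$$
This function is lower semicontinuous on the compact space $\mathcal T$, so it has a minimizer $\mu_n$. All three terms are nonnegative, and $\Psi_n(\mu_n)\le\Phi(\mu)+\mathcal D(\mu)/n$. Hence
$$\mu_n\to\mu,\qquad\limsup_n\Phi(\mu_n)\le\Phi(\mu).$$
By (M1), it suffices to prove $\mathcal I(\mu_n)\le\Phi(\mu_n)$ for each $n$.

Fix $n$ and write $\nu=\mu_n$. Both $\mathcal D(\nu)$ and $\Phi(\nu)$ are finite. Let $A$ be a model attaining $\mathcal D(\nu)$, and let $Y,\xi$ be as in (M3). Given $\eta>0$, take $P$ and $\nu_h$ from Lemma 2. The inequality $\Psi_n(\nu_h)\ge\Psi_n(\nu)$, together with (5) and (6), gives
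$$\mathcal D(\nu_h)\ge\mathcal D(\nu)-C\eta h-o(h),\tag{10}$$
where $C$ does not depend on $\eta$ or $P$.

We now bound $\mathcal D(\nu_h)$ from above. Put $B=A-\frac h2P(A)$ and $A_h=B+\sqrt hG$. The field $P$ and its derivative $y\mapsto JP(A)\#y$ are bounded uniformly in $k$ and $A$. So for small $h$, independent of $k$, the map $A\mapsto B$ is a diffeomorphism of $\mathbb M_k$. Expanding the logarithm of its Jacobian determinant gives
$$H_k(B)=H_k(A)-\tfrac h2\mathbb E\langle\mathbf 1,JP(A)\rangle+O(h^2),$$
uniformly in $k$. By (F3),
$$H_k(A_h)\ge H_k(B)+\tfrac h2I_k(A_h).$$
Also, uniformly in $k$,
$$\mathbb E\|A_h\|^2=\mathbb E\|A\|^2-h\,\mathbb E\langle A,P(A)\rangle+Nh+O(h^2).$$

By (M2), $A_h$ is a model for $\nu_h$. Insert the last three displays in the formula for $D_k(A_h)$, take the limit along $\omega$, and use (M3):
$$\mathcal D(\nu_h)+\tfrac h2\mathcal I(\nu_h)\le\mathcal D(\nu)+\tfrac h2\big(N-\langle Y,P(Y)\rangle+\langle\xi,P(Y)\rangle\big)+O(h^2).$$
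Since $N=\langle Y,\xi\rangle$, the expression in parentheses equals $\Phi(\nu)+\langle Y-\xi,\ \xi-P(Y)\rangle$. Comparing with (10) and dividing by $h/2$, we get
$$\mathcal I(\nu_h)\le\Phi(\nu)+\big(2C+\|Y-\xi\|\big)\eta+o(1).$$
Let $h\to0$, using $\nu_h\to\nu$ and (M1). Then let $\eta\to0$. ∎

### 4.3 Completion of the proof

Let $X$ be as in Theorem A. By embeddability there are uniformly bounded deterministic tuples $a^{(k)}\in\mathbb M_k$ converging to $X$ in moments. They exist for all sizes $k$, by taking direct sums and padding with zeros.

For small $s>0$, (M2) shows that $a^{(k)}+\sqrt sG$ is a model for the law of $X+\sqrt sS$, and its $D_k$ is bounded in $k$. By Lemma 1(a), $\Phi(\nu_{X+\sqrt sS})\le\Phi^*(X+\sqrt sS)\le\Phi^*(X)$. Proposition 3 and (M1), with $s\to0$, give
$$\mathcal I(\nu_X)\le\Phi^*(X).$$

Fix $\varepsilon>0$, and consider the set of $k$ for which some random $A\in\mathbb M_k$ has $\mathbb E\,d(\nu_A,\nu_X)<\varepsilon$ and $I_k(A)<\Phi^*(X)+\varepsilon$. We have shown that this set lies in every nonprincipal ultrafilter, so it is cofinite. Hence there is a sequence $A$ such that, as $k\to\infty$,
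$$\nu_A\to\nu_X\text{ in probability},\qquad\limsup_kI_k(A)\le\Phi^*(X).\tag{11}$$

**Imposing the norm bound.** Choose $\|X\|_\infty<R_0<R_1<R_2<R$. Choose a smooth $\phi:\mathbb R\to[-R_1,R_1]$ with $0\le\phi'\le1$ and $\phi(x)=x$ on $[-R_0,R_0]$.

Let $T$ be the derivative at $A$ of the map $A\mapsto\phi(A)=(\phi(A_j))_j$. It is symmetric, and its eigenvalues are the divided differences of $\phi$ at pairs of eigenvalues of each $A_j$. By (11), the expected proportion of eigenvalues of $A_j$ outside $[-R_0,R_0]$ tends to zero. Therefore
$$\alpha_k:=k^{-2}\,\mathbb E\operatorname{Tr}\big((1-T)^2\big)\to0 .$$

Put $s_k=\sqrt{\alpha_k}+1/k$ and $A'=\phi(A)+\sqrt{s_k}\,G$. For a test field $f$, split
$$\operatorname{div}f(A')=\operatorname{Tr}\big(Df(A')T\big)+\operatorname{Tr}\big(Df(A')(1-T)\big).$$
Integrate the first term by parts in $A$ and the second in $G$. With $\Xi$ the score of $A$, this gives
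$$k^{-2}\mathbb E\operatorname{div}f(A')=\mathbb E\big\langle\Xi+s_k^{-1/2}(1-T)G,\ f(A')\big\rangle .$$
So $I_k(A')\le I_k(A)+\alpha_k/s_k$ by (F1). The normalized rank of $\phi(A_j)-A_j$ tends to zero in probability. Hence $A'$ also satisfies (11). In addition, $\mathbb P(\|A'\|_\infty\le R_2)\to1$.

Let $\theta$ be a $[0,1]$-valued Lipschitz function of $\|\cdot\|_\infty$, equal to $1$ up to $R_2$ and to $0$ beyond $R$. On $\mathbb M_k$ it is $C\sqrt k$-Lipschitz. If $\rho$ is the density of $A'$, let $A''$ have density $\theta^2\rho/c_k$, where $c_k=\int\theta^2\rho\to1$. The total variation distance between $A''$ and $A'$ tends to zero, and
$$I_k(A'')^{1/2}\le c_k^{-1/2}\big(I_k(A')^{1/2}+2Ck^{-3/2}\big).$$
We may therefore assume that $\|A\|_\infty\le R$ in (11). On $[-R,R]$ the function $x$ is a uniform limit of Laurent polynomials in its Cayley transform. So the moments of $A$ converge in probability to those of $X$.

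**Convergence of the Fisher information.** Let $\Xi$ be the score of $A$ and $\xi$ the conjugate system of $X$. For self-adjoint $p\in\mathcal P^N$,
$$\mathbb E\|\Xi-p(A)\|^2=I_k(A)-2\,\mathbb E\langle\mathbf 1,Jp(A)\rangle+\mathbb E\|p(A)\|^2=I_k(A)-\Phi^*(X)+\|\xi-p(X)\|^2+o(1).$$
The left side is nonnegative and $p$ is arbitrary. This gives the known inequality $\liminf_kI_k(A)\ge\Phi^*(X)$ (compare [JP]). Thus $I_k(A)\to\Phi^*(X)$, and moreover
$$\lim_k\mathbb E\|\Xi-p(A)\|^2=\|\xi-p(X)\|^2.\tag{12}$$

**The Stam inequality.** Let $\Gamma=\Gamma_R(X;m,k,\gamma)$ and $p_k=\mathbb P(A\in\Gamma)$, so that $p_k\to1$. Condition on whether $A\in\Gamma$, and use both parts of (F2):
$$\tfrac N2\log\frac{2\pi eN}{I_k(A)}\le H_k(A)\le\frac{\log2}{k^2}+p_k\big(k^{-2}\log\operatorname{vol}\Gamma+N\log k\big)+(1-p_k)\tfrac N2\log(2\pi eR^2).$$
Taking $\liminf_k$ proves (1), and completes the proof of Theorem A. ∎

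## 5. Polynomial Stein kernels

In this section $\mathcal A=\mathcal P$. Let $Z$ be a bounded tuple with conjugate system $\xi$. Define
$$\partial_j^*(p\otimes q)=p\,\xi_j\,q-\big((1\otimes\tau)\partial_jp\big)\,q-p\,\big((\tau\otimes1)\partial_jq\big),\tag{13}$$
with everything evaluated at $Z$. For $V\in M_N(\mathcal P\otimes\mathcal P^{op})$ put $(J_Z^*V)_i=\sum_j\partial_j^*V_{ij}$. The Leibniz rule shows that $(V(Z),J_Z^*V)$ is a Stein pair [V5, Proposition 4.1].

To transfer a Stein pair to matrices, we need to approximate it by pairs of this form. This is possible after almost every semicircular perturbation. Obtaining regularity at almost every time along the free heat flow is an idea from [D2].

**Lemma 4.** *Let $(U,b)$ be a Stein pair for a bounded tuple $X$. Let $Z_s=X+S_s$, where $(S_s)$ is an $N$-dimensional free Brownian motion free from $X$. For almost every $s>0$ and every $\eta>0$, there is $V=V^\dagger\in M_N(\mathcal P\otimes\mathcal P^{op})$ with*
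$$\|\mathbf 1-V(Z_s)\|\le\|\mathbf 1-U\|+\eta,\qquad\|J_{Z_s}^*V\|\le\|b\|+\eta .$$

*Proof.* Let $E_s$ be the conditional expectation onto $M_s=W^*(Z_s)$. By Lemma 1, $Z_s$ has conjugate system $E_s(S_s)/s$, and
$$U_s=(E_s\otimes E_s)U,\qquad b_s=E_sb$$
form a Stein pair for $Z_s$. Clearly $\|\mathbf 1-U_s\|\le\|\mathbf 1-U\|$ and $\|b_s\|\le\|b\|$. Write $\nabla V$ for the family of all $(\partial_l\otimes1)V_{ij}$ and $(1\otimes\partial_l)V_{ij}$.

**Step 1.** We show that every polynomial matrix $V$ satisfies
$$\|J_{Z_s}^*V\|^2\le s^{-1}\|V(Z_s)\|^2+\|\nabla V(Z_s)\|^2.\tag{14}$$
This is a form of the free Skorokhod inequality; compare [BS].

Work with polynomials in $(x,z)$, evaluated at $(X,Z_s)$, and let $\partial_j$ differentiate in $z_j$. By Lemma 1(b), the polynomial $(z_j-x_j)/s$ is a conjugate variable on this larger algebra. Define $\kappa_j$ by (13), with this polynomial in place of $\xi_j$. Then $\kappa_j$ takes polynomial values and is adjoint to $\partial_j$. For a row $(v_j)$ of $V$ we therefore have $\sum_j\partial_j^*v_j=E_s\sum_j\kappa_jv_j$.

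The Leibniz rule and coassociativity give
$$\partial_i\kappa_j=s^{-1}1_{i=j}\,\mathrm{id}+(1\otimes\kappa_j)(\partial_i\otimes1)+(\kappa_j\otimes1)(1\otimes\partial_i).$$
Hence
$$\Big\|\sum_j\kappa_jv_j\Big\|^2=\sum_{i,j}\langle v_i,\partial_i\kappa_jv_j\rangle=s^{-1}\|v\|^2+2\sum_{i,j}\big\langle(1\otimes\partial_j)v_i,\ (\partial_i\otimes1)v_j\big\rangle\le s^{-1}\|v\|^2+\|\nabla v\|^2 .$$
Summing over the rows proves (14).

**Step 2.** For $p\in\mathcal P$, the conditional expectation of $p(Z_{s+h})$ onto $W^*(X,S_s)$ is a polynomial in $Z_s$, by the moment formula used in Lemma 1. It follows that $E_{s+h}E_s=E_{s+h}$ on $L^2(W^*(X))$. So $U_{s+h}$ is an orthogonal projection of $U_s$, and
$$\|U_s-U_{s+h}\|^2=\|U_s\|^2-\|U_{s+h}\|^2 .$$
The function $s\mapsto\|U_s\|^2$ is thus monotone, and hence differentiable almost everywhere.

Fix a point $s$ of differentiability. Then $\|U_s-U_{s+h}\|^2=O(h)$. By density of polynomials, for small $h$ we can choose polynomial matrices $W_h$ with
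$$\|W_h(Z_{s+h})-U_s\|^2\le Ch,\tag{15}$$
where $C$ does not depend on $h$.

**Step 3.** Write $Z_{s+h}=Z_s+\sqrt hS'$. Apply the map $q\mapsto\bar q$ of Lemma 1(a) in each tensor factor of $W_h(Z_s+\sqrt hS')$. This gives a polynomial matrix $V_h$ with
$$V_h(Z_s)=E_s^{\otimes2}\big[W_h(Z_{s+h})\big],\qquad\nabla V_h(Z_s)=E_s^{\otimes3}\big[\nabla W_h(Z_{s+h})\big].$$
By (15), $V_h(Z_s)\to U_s$ as $h\to0$.

Consider the $2N$ maps
$$a\otimes a'\otimes a''\mapsto aS_l'a'\otimes a'',\qquad a\otimes a'\otimes a''\mapsto a\otimes a'S_l'a''$$
on $L^2(M_s)^{\otimes3}$. They are isometries whose ranges are orthogonal to each other and to $L^2(M_s)^{\otimes2}$. By Lemma 1(b), their adjoints send the entries of $W_h(Z_{s+h})$ to the components of $\sqrt h\,\nabla V_h(Z_s)$. Their adjoints annihilate the entries of $U_s$. Bessel's inequality and (15) give
$$h\|\nabla V_h(Z_s)\|^2\le\|W_h(Z_{s+h})-U_s\|^2\le Ch.$$

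By (14), $J_{Z_s}^*V_h$ is bounded as $h\to0$. Testing against polynomials shows that it converges weakly to $b_s$. Thus $(U_s,b_s)$ lies in the weak closure of the linear space of pairs $(V(Z_s),J_{Z_s}^*V)$, and hence in its norm closure.

This gives a $V$ satisfying both inequalities. Replacing $V$ by $(V+V^\dagger)/2$ preserves them, because $\mathbf 1^\dagger=\mathbf 1$ and $J^*_{Z_s}(V^\dagger)=(J^*_{Z_s}V)^*$. ∎

## 6. Proofs of Theorem B and Corollary C

We prove a quantitative statement.

**Proposition 5.** *Let $X$ be embeddable, let $(U,b)$ be a Stein pair for $X$ on $\mathcal P$, and let $R=\|X\|_\infty+1$. For all $m$, $\gamma>0$ and $0<\varepsilon<1$,*
$$\liminf_kk^{-2}\log K_\varepsilon\big(\Gamma_R(X;m,k,\gamma)\big)\ \ge\ \big(N-\|\mathbf 1-U\|^2\big)|\log\varepsilon|-\tfrac12\big(1+\|b\|^2\big).$$

*Proof.* Fix $\alpha>\|\mathbf 1-U\|^2$ and $\beta>\|b\|^2$. By Lemma 4 we can choose a small $s$ and a polynomial matrix $V=V^\dagger$ such that $Z=Z_s$ has the following properties:

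* $\|Z\|_\infty<R$;
* the moments of $Z$ of degree at most $m$ are within $\gamma/2$ of those of $X$;
* $\|\mathbf 1-V(Z)\|^2<\alpha$ and $\|J_Z^*V\|^2<\beta$.

The tuple $Z$ is embeddable by asymptotic freeness, and $\Phi^*(Z)\le N/s$. Let $A$ be the matrix models for $Z$ given by Theorem A, with scores $\Xi$. With probability tending to one, $A$ lies in $\Gamma:=\Gamma_R(X;m,k,\gamma)$.

Since $V=V^\dagger$, the formula $Ty=V(A)\#y$ defines a real-linear map on $\mathbb M_k$. Its norm is bounded uniformly in $k$ and $A$. For a smooth field $f$, apply the score identity to the field $T^{\mathsf T}f$. With $(e_a)$ an orthonormal basis of $\mathbb M_k$, this gives
$$k^{-2}\,\mathbb E\operatorname{Tr}\big(T^{\mathsf T}Df(A)\big)=\mathbb E\langle B,f(A)\rangle,\qquad B=T\Xi-k^{-2}\sum_a(\partial_{e_a}T)e_a .\tag{16}$$

By (2), $B$ is given by the formula for $J_Z^*V$, with $(Z,\xi,\tau)$ replaced by $(A,\Xi,\operatorname{tr})$. Approximate $\xi$ by polynomials, and use (12) and convergence of moments. We obtain
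$$\mathbb E\|B\|^2\to\|J_Z^*V\|^2<\beta .$$
Again by (2),
$$\mathbb E\|(1-T)G\|^2=\mathbb E\|\mathbf 1-V(A)\|^2\to\|\mathbf 1-V(Z)\|^2<\alpha .$$

Split $\operatorname{div}f=\operatorname{Tr}(T^{\mathsf T}Df)+\operatorname{Tr}((1-T)^{\mathsf T}Df)$. Use (16) on the first term and Gaussian integration by parts on the second:
$$k^{-2}\,\mathbb E\operatorname{div}f(A+\sqrt tG)=\mathbb E\big\langle B+t^{-1/2}(1-T)G,\ f(A+\sqrt tG)\big\rangle .$$
The two summands are orthogonal, because $G$ is centered and independent of $A$. So for all large $k$ and all $t>0$,
$$I_k(A+\sqrt tG)\le\beta+\alpha/t .$$
Integrate de Bruijn's identity from $\varepsilon^2$ to $1$, and use $H_k(A+G)\ge H_k(G)=\frac N2\log2\pi e$:
$$H_k(A+\varepsilon G)\ge\tfrac N2\log2\pi e-\tfrac\beta2-\alpha|\log\varepsilon|.\tag{17}$$

Now cover $\Gamma$ by $K=K_\varepsilon(\Gamma)$ balls of radius $\varepsilon$. Let $c(A)$ be the center of the first ball containing $A$ if $A\in\Gamma$, and $0$ otherwise. Then $c(A)$ takes at most $K+1$ values, and
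$$\mathbb E\|A-c(A)+\varepsilon G\|^2\le(N+1)\varepsilon^2+o(1).$$
Conditioning on $c(A)$ and applying (F2) gives
$$H_k(A+\varepsilon G)\le k^{-2}\log(K+1)+\tfrac N2\log\big(2\pi e(1+\tfrac1N)\varepsilon^2\big)+o(1).$$
Combine this with (17) and $N\log(1+1/N)\le1$:
$$\liminf_kk^{-2}\log K\ge(N-\alpha)|\log\varepsilon|-\tfrac12(1+\beta).$$
Finally let $\alpha\downarrow\|\mathbf 1-U\|^2$ and $\beta\downarrow\|b\|^2$. ∎

**Proof of Theorem B.** Proposition 5 and (3) give $\delta_0(X)\ge N-\|\mathbf 1-U\|^2$ for every Stein pair. Hence $\delta_0(X)\ge\sigma(X)$.

If $\Phi^*(X)<\infty$, we can take $U=\mathbf 1$. If $\partial$ is closable, its adjoint is densely defined, so the kernels $U$ of Stein pairs are dense in $\mathcal K(M)$. In both cases $\sigma(X)=N$. The bound $\delta_0(X)\le N$ always holds [V3]. ∎

**Proof of Corollary C.** (1) Put $b_\Gamma=\beta_1^{(2)}(\Gamma)-\beta_0^{(2)}(\Gamma)+1$. We have $\sigma(X)=b_\Gamma$ by [CN, Proposition 5.1], and $\delta^*(X)=b_\Gamma$ by [MS]. Hyperlinearity means that $X$ is embeddable. Theorem B and [BCG] then give
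$$b_\Gamma=\sigma(X)\le\delta_0(X)\le\delta^*(X)=b_\Gamma .$$
If $\beta_1^{(2)}(\Gamma)>0$, then $\Gamma$ is infinite, $L\Gamma$ is diffuse, and $\delta_0(X)>1$. On the other hand, every finite generating tuple has $\delta_0\le1$ when the algebra is diffuse with a Cartan subalgebra [V3], or is strongly $1$-bounded [J2].

(2) One direction is (1). The other is the theorem that $L\Gamma$ is strongly $1$-bounded when $\Gamma$ is infinite, finitely presented and sofic with $\beta_1^{(2)}(\Gamma)=0$ [S3, HJK].

(3) The $q$-Gaussian tuples are embeddable [Sn] and have finite free Fisher information [MiSp]. Apply (1) of Theorem A. ∎
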